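\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Blow up for the Lake Equations]{Blow up for the Lake Equations \\ with a Steep Shore}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $C^\infty$ solutions of the lake equations can become singular in finite time. The lake is a smooth bounded domain, and its depth vanishes like a power of the distance to the shore. The result holds for all sufficiently small positive powers, while the power zero gives the globally regular 2D Euler equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subseteq\mathbb R^2$ be a smooth, bounded, simply connected domain. The lake equations on $D$ are
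\begin{equation}\label{1.1}
u_t+u\cdot\nabla u+\nabla p=0,\qquad \dv(bu)=0,\qquad u\cdot n|_{\partial D}=0,
\end{equation}
where $u$ is the vertically averaged velocity of a fluid in a basin of depth $b$. We take the standard model of a sloping shore, $b=d^a$. Here $a>0$, and $d\in C^\infty(\bar D)$ is positive in $D$, with $d=0$ and $\nabla d\ne0$ on $\partial D$. The constraint then reads $d\dv u+a\,u\cdot\nabla d=0$, so the system has smooth coefficients. The flow preserves the measure $b\,dx$, and the (clockwise) vorticity $\omega:=\partial_2u_1-\partial_1u_2$ satisfies
\begin{equation}\label{1.2}
\omega_t+\dv(u\omega)=0,\qquad\text{that is,}\qquad(\partial_t+u\cdot\nabla)\frac\omega b=0.
\end{equation}

When the depth is bounded away from zero, solutions are global and retain their regularity, by results of Levermore, Oliver, and Titi \cite{LOT} and Oliver \cite{Ol}. For $b=d^a$ with any $a>0$, Bresch and M\'etivier \cite{BM} proved global existence and uniqueness of weak solutions with $\omega_0/b\in L^\infty$. Lacave, Nguyen, and Pausader \cite{LNP} treated more general lakes, and Al Taki and Lacave \cite{AL} obtained global classical solutions when $\omega_0/b$ is also regular. Boundedness of $\omega_0/b$ forces the vorticity to vanish at the shore, which a smooth velocity field need not do. Global regularity for general smooth data is therefore left open by these works.

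Singularities are known in several neighboring problems. If $a=1$ and $D$ is a half-plane, then \eqref{1.1} is the axisymmetric 3D Euler equation without swirl, for which Elgindi \cite{El} found $C^{1,\alpha}$ solutions that blow up. The low regularity of the data is essential in his construction. Chen and Hou \cite{CH} gave a computer-assisted proof of blow up from smooth data at a wall, driven by swirl or buoyancy, neither of which is present in \eqref{1.1}. Kiselev, Ryzhik, Yao, and Zlato\v s \cite{KRYZ} turned the double-exponential growth discovered by Kiselev and \v Sver\'ak \cite{KS} into blow up of modified SQG patches, for small values of the parameter. For the 2D Euler equation, Kiselev and Zlato\v s \cite{KZ} showed that vorticity can lose continuity on a domain with interior cusps. They observed that odd symmetry preserves the sign of $\omega$ on half of the domain. This sign, the conserved distribution of $\omega$, and the Hopf lemma then drive boundary particles toward the axis of symmetry, whatever happens in the bulk.

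Here we use this idea in Theorem \ref{T.1.2}. Our main result is that the answer to the regularity question for \eqref{1.1} is negative. No cusp is needed, because compression of a sloping shore amplifies the vorticity on it. To our knowledge, this is the first example of blow up for \eqref{1.1} on a smooth domain from $C^\infty$ data.

Assume that $D$ and $d$ are symmetric under $x_1\mapsto-x_1$, and that near the origin $D$ coincides with $H:=\{x_2>0\}$ and $d=x_2$. A smoothed stadium resting on the $x_1$-axis is an example. For small $a$, each $\omega_0\in C^\infty(\bar D)$ generates a unique solution $u\in C^\infty([0,T^*)\times\bar D)$ with a maximal time of existence $T^*\in(0,\infty]$ (see Section~\ref{S2}).

\begin{theorem}\label{T.1.1}
There is $a_0=a_0(D,d)\in(0,1)$ such that for each $a\in(0,a_0)$ there is $\omega_0\in C^\infty(\bar D)$, odd in $x_1$ and non-negative for $x_1>0$, for which
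\[
T^*<\infty\qquad\text{and}\qquad\int_0^{T^*}\|\nabla u(t,\cdot)\|_{L^\infty}\,dt=\infty.
\]
\end{theorem}

{\it Remark.} Since $\mu u(\mu t,x)$ is also a solution, the data can be made arbitrarily small in any $C^k$ norm. Our proof needs $a$ to be small. It does not cover the linear beach $a=1$, and it gives no profile of the singularity.

\smallskip
For arbitrary data with this symmetry and sign, we obtain an analog of the dichotomy in \cite{KZ}.

\begin{theorem}\label{T.1.2}
Let $a\in(0,a_0)$, and let $\omega_0\in C^\infty(\bar D)$ be odd in $x_1$ and non-negative for $x_1>0$. If $\omega_0$ vanishes on $\partial D$, then $\omega$ is bounded on $[0,T^*)\times D$. Otherwise, either $T^*<\infty$ or $\|\omega(t,\cdot)\|_{L^\infty}\to\infty$ as $t\to\infty$.
\end{theorem}

To prove Theorem \ref{T.1.1}, we give each shore particle a clock that runs at the rate of its vorticity. Positivity of a boundary kernel makes neighboring particles separate on the logarithmic scale, exponentially in their clock time. Those nearer to the origin are then compressed more, so their clocks run much faster. It follows that no clock can pass a fixed threshold while the solution is smooth, although each runs at a rate bounded below.

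We use the hyperbolic approximation of the velocity from \cite{KS}. The dynamics on the shore is close to a one-dimensional model of the type studied in \cite{CC,CHKLSY}, and the monotonicity in Lemma \ref{L.2.2} is of the kind used for such models in \cite{HQWW}.

\section{The Biot-Savart law and local solutions}\label{S2}

With $\nabla^\perp:=(-\partial_2,\partial_1)$, the velocity is recovered from $\omega$ by
\begin{equation}\label{2.1}
u=\frac{\nabla^\perp(b\Psi)}b=\nabla^\perp\Psi+a\frac\Psi d\nabla^\perp d,\qquad
L\Psi:=-\Delta\Psi-a\dv\Big(\frac\Psi d\nabla d\Big)=\omega,\qquad\Psi|_{\partial D}=0.
\end{equation}
Indeed, two admissible velocities with the same vorticity differ by some $\nabla\pi$, and then $\int_Db|\nabla\pi|^2=0$.

For functions vanishing on $\partial D$, division by $d$ costs one derivative in H\"older and Sobolev norms. So for small $a$, the operator $L$ is a small perturbation of the Dirichlet Laplacian. It is therefore invertible, and with $C$ independent of $a$ we have
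\begin{equation}\label{2.2}
\|\Psi\|_{W^{2,4}}\le C\|\omega\|_{L^4},\qquad\|\Psi\|_{C^{2,1/2}}\le C\|\omega\|_{C^{1/2}}.
\end{equation}
The bounds $\|\Psi\|_{C^{k+2,1/2}}\le C_k\|\omega\|_{C^{k,1/2}}$ follow by induction on $k$ (see \cite{BCM} for the general theory). Difference quotients along the flow of $\nabla^\perp d$, which preserves $d$, give $\nabla^\perp d\cdot\nabla\Psi\in C^{k+1,1/2}$. In boundary coordinates $(s,d)$, the equation then becomes $\partial_d^2\Psi+a\partial_d(\Psi/d)=f$ with $f\in C^{k,1/2}$. Hence $\partial_d(\Psi/d)=\int_0^1\xi^{1+a}f(s,\xi d)\,d\xi$ and $\partial_d^2\Psi$ are in $C^{k,1/2}$ as well.

Thus $u$ is tangent to $\partial D$ and is one derivative smoother than $\omega$. The usual iteration for $\omega_t+u\cdot\nabla\omega=-\omega\dv u$ is, for a short time, bounded in $C^{1,1/2}$ and contracting in $C^{1/2}$. This gives a unique local solution. The standard product and interpolation inequalities yield
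\[
\|\omega(t)\|_{C^{k,1/2}}\le C_k\|\omega_0\|_{C^{k,1/2}}\exp\Big(C_k\int_0^t\|\nabla u\|_{L^\infty}ds\Big),
\]
so the solution stays smooth as long as the last integral is finite. By uniqueness, if $\omega_0$ is odd in $x_1$, then so are $\omega$, $\Psi$, and $u_1$. Also, \eqref{1.2} gives
\begin{equation}\label{2.3}
\int_D|\omega(t)|^8dx\le C\int_D\Big|\frac{\omega(t)}b\Big|^8b\,dx=C\int_D|\omega_0|^8d^{-7a}dx.
\end{equation}

We will need two facts about the ordinary Laplacian. Let $F\in L^\infty(H)$ be odd in $x_1$ and vanish for large $|x_1|$. Let $\Phi$ be its Dirichlet Green potential in the quadrant $Q:=(0,\infty)^2$, extended oddly to $H$. For $r>0$ define
\begin{gather*}
\|F\|_r:=\|F(r\,\cdot)\|_{L^4(H\cap\{1/2<|x|<2\})},\qquad
N_r(F):=\int_0^\infty\min\Big\{\frac{r'}r,\frac r{r'}\Big\}^2\|F\|_{r'}\frac{dr'}{r'},\\
\lambda_r:=\frac4\pi\int_{Q\setminus B_r}\frac{y_1y_2}{|y|^4}F(y)\,dy,\qquad
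\Phi_r(x):=\frac{\Phi(rx)}{r^2}-\lambda_rx_1x_2,\qquad
S_F(r):=-r\partial_r\frac{\partial_2\Phi(r,0)}r.
\end{gather*}

\begin{lemma}\label{L.2.1}
We have
\begin{gather}
\|\Phi_r\|_{W^{2,4}(H\cap\{1/4<|x|<4\})}+\|\partial_2(\Phi/x_2)\|_r\le CN_r(F),\label{2.4}\\
|S_F(r)|\le CN_r(F)+C\|F(r\,\cdot)\|_{C^{1/4}(H\cap B_{1/8}(1,0))}.\label{2.5}
\end{gather}
\end{lemma}

\begin{proof}
By scaling, take $r=1$. Then $\Phi$ is the Newtonian potential of the odd-odd extension of $F$. The region $|y|<1/8$ contributes at most $C\int_{|y|<1/8}|F|$, and the region $1/8<|y|<8$ is handled by the Calder\'on-Zygmund inequality. For $|y|>8$ and $|x|<4$, expanding the logarithm shows that the Green's function of $Q$ is $\frac4\pi x_1x_2y_1y_2|y|^{-4}+O(|y|^{-4})$, with the same bound for $x$-derivatives of the error. This estimates $\Phi_1$.

Next, $\partial_2(\Phi/x_2)=\partial_2(\Phi_1/x_2)$, which is controlled directly where $x_2>1/4$. Where $|x_1|>1/4$, we write it as $\int_0^1\xi\,\partial_2^2\Phi_1(x_1,\xi x_2)d\xi$ and use Minkowski's inequality. Finally, \eqref{2.5} is the boundary Schauder estimate for $\Phi_1$, since $x_1x_2$ does not contribute to $S_F$.
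\end{proof}

\begin{lemma}\label{L.2.2}
If $F(x)=g(x_1)$ with $g$ odd, Lipschitz, and compactly supported, then
\[
S_F(r)=\int_0^\infty m(s)\big[g(rs)-rs\,g'(rs)\big]ds,\qquad
m(s):=\frac1{\pi s^2}\Big(\frac{1+s^2}2\log\Big|\frac{1+s}{1-s}\Big|-s\Big).
\]
Moreover, $\pi m(s)\ge\min\{s,s^{-3}\}$ and $\int_0^\infty m(s)(s^{-1}+s^{3/2})ds<\infty$.
\end{lemma}

\begin{proof}
Let $l(s):=\log|\frac{1+s}{1-s}|$ and $G(s):=g(rs)$. Integrating the Poisson kernel in $y_2$ gives $r^{-1}\partial_2\Phi(r,0)=\frac1\pi\int_0^\infty Gl\,ds$. Since $\int_0^\infty G'ds=0$, we get $\pi S_F(r)=-\int_0^\infty G'(sl-2)ds$. Now write $G'=G/s+s(G/s)'$ and integrate the first term by parts, using $sl-2=(\frac{s^2-1}2l-s)'$. This yields the formula. The lower bound follows from $l(s)\ge2\min\{s,s^{-1}\}$. The last claim holds because $m=O(s)$ at $0$ and $m=O(s^{-3})$ at $\infty$.
\end{proof}

\section{Proof of Theorem \ref{T.1.1}}

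After rescaling, we can assume that $D\cap B_{100}=H\cap B_{100}$ and $d=x_2$ there. Fix a smooth radial $\chi$ with values in $[0,1]$, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. For $\ell\in(0,1/4)$ let
\[
\theta:=\frac a{1+a},\qquad\gamma:=\frac\theta2,\qquad h(z):=\frac z{(\ell^2+z^2)^{(1+\gamma)/2}},\qquad\omega_0(x):=\chi(x)h(x_1).
\]
Note that $|h(z)|\le|z|^{-\gamma}$ and
\begin{equation}\label{3.1}
-\gamma\le zh'(z)/h(z)\le1.
\end{equation}

We will choose, in this order, a small $c_0>0$, a small $\eps>0$, a large $K\ge1/\eps$, a small $a$, and a small $\ell$. Positive constants $C,c$ depend on none of these, and $C_*,c_*$ may depend on $c_0,\eps,K$ but not on $a,\ell$. We only consider times $t<\min\{T^*,a\}$. By \eqref{2.2} and \eqref{2.3} we have $\|u\|_{L^\infty}\le C$, so each particle moves by at most $Ca\le1/100$. In particular, $\omega$ is supported in $B_{0.51}$.

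Let $Y(t,\cdot)=(Y_1,Y_2)$ be the inverse of the flow map and let $\Lambda:=\log(x_2/Y_2)$. Then $\Lambda$ is the time integral of $u_2/x_2$ along trajectories, so it is smooth up to the shore, and
\begin{equation}\label{3.2}
\omega=\chi(Y)h(Y_1)e^{a\Lambda}.
\end{equation}
Thus $\omega\ge0$ for $x_1>0$. Let $(X(t,z),0)$ be the trajectory starting at $(z,0)$, and let $Z(t,r):=Y_1(t,r,0)$ be the inverse of $X(t,\cdot)$. Define
\[
\Omega(t,r):=h(Z(t,r))e^{a\Lambda(t,r,0)}\quad(0<r\le1),\qquad\Omega(t,r):=\Omega(t,1)\quad(r>1).
\]
For $z\in(0,3/2]$, the clock of a shore particle and its logarithmic stretching are
\[
\tau(t,z):=\int_0^t\Omega(s,X(s,z))\,ds,\qquad\rho(t,z):=\log\frac{z\,\partial_zX(t,z)}{X(t,z)}.
\]
We have $\partial_t\rho=S(t,X)$, where $S(t,r):=r\partial_r(u_1(t,r,0)/r)$. On the shore, the constraint in \eqref{1.1} reads $\partial_1u_1+(1+a)\partial_2u_2=0$. Hence $e^{a\Lambda}=(\partial_zX)^{-\theta}$ there, and
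\begin{equation}\label{3.3}
\Omega(t,X(t,z))=h(z)\Big(\frac z{X(t,z)}\Big)^\theta e^{-\theta\rho(t,z)}\qquad\text{when }X(t,z)\le1.
\end{equation}

We will control the regularity of $\omega$ only in the shrinking sector
\[
\mathcal C_t:=\{x_1>0,\ 0\le k\le K\},\qquad\text{where}\quad k=k(t,x):=e^{t/a}x_2/x_1.
\]
Let $\Sigma_t:=\mathcal C_t\cap\bar B_1$. We claim that the following hold for all $0\le s\le t<\min\{T^*,a\}$.
\begin{itemize}
\item[(A)] $x_1|\nabla Y|\le10Y_1$ and $x_1|\partial_2Y_1|\le a^{1/4}Y_1$ on $\Sigma_t$ (with the operator norm of $\nabla Y$).
\item[(B)] $|\Lambda(t,x)-\Lambda(t,x')|\le a^{-1/2}\delta^{1/2}$ if $x,x'\in\Sigma_t$ and $\delta:=|x-x'|/x_1\le1/100$.
\item[(C)] $Y_1(t,x)\le4Z(t,|x|)$ on $Q\cap B_{3/4}$.
\item[(D)] $\rho(t,z)\ge-\eps$ and $\rho(t,z)-\rho(s,z)\ge c_0[\tau(t,z)-\tau(s,z)]-1$ for $z\in(0,3/2]$.
\item[(E)] $\rho(t,z)\le1/a$ for $z\in(0,3/2]$.
\end{itemize}
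They hold with better constants at time $0$. Since $Y_1/x_1$, $Y_2/x_2$, and $X/z$ are smooth and positive up to the origin, the best constants in them depend continuously on time. It therefore suffices to assume (A)--(E) on an interval $[0,T]$ and to improve each of them there. We often omit $t$ from the notation.

\medskip\noindent{\bf Step 1: The vorticity.}
Let $\sigma(r):=r\partial_r\log h(Z(r))$. This is $e^{-\rho}zh'(z)/h(z)$ at $z=Z(r)$, so \eqref{3.1} and (D) give
\begin{equation}\label{3.4}
-a\le\sigma(r)\le e^{-\rho(t,Z(r))}\le1+2\eps\qquad(r\le1).
\end{equation}
Together with (B), and with \eqref{3.3} and (E) at $r=1$, this yields
\begin{equation}\label{3.5}
\frac12\Big(\frac{r'}r\Big)^{-C\sqrt a}\le\frac{\Omega(r')}{\Omega(r)}\le2\Big(\frac{r'}r\Big)^{3/2}\quad(r\le r'),\qquad c\le\Omega(1)\le C.
\end{equation}
Applying (A) and (B) along vertical segments, we get
\begin{equation}\label{3.6}
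\Big|\log\frac{Y_1(x)}{Z(x_1)}\Big|+\Big|\log\frac{h(Y_1(x))e^{a\Lambda(x)}}{\Omega(x_1)}\Big|\le C_*a^{1/4}\qquad(x\in\Sigma_t).
\end{equation}
From (A), (B), and \eqref{3.2} we also see that for $x,x'\in\mathcal C_t$ with $\delta=|x-x'|/x_1\le1/2$,
\begin{equation}\label{3.7}
|\omega(x)|\le C_*\Omega(x_1),\qquad|\omega(x)-\omega(x')|\le C_*\Omega(x_1)\delta^{1/2}.
\end{equation}

Outside the sector we use the conserved distribution of $\omega/b$ to show that
\begin{equation}\label{3.8}
\Big(r^{-2}\int_{H\cap B_r}|\omega|^8dx\Big)^{1/8}\le C\Omega(r)\qquad(r>0).
\end{equation}
For $r\ge3/4$ this follows from \eqref{2.3}. For $r<3/4$, let $A:=4Z(r)$ and define $B$ by $AB^{1+a}=r^{2+a}$. By (C), the set $E:=Y(H\cap B_r)$ lies in $\{|y_1|\le A\}$, and $\int_Ey_2^ady\le2r^{2+a}$. On $E$, \eqref{3.1} gives
\[
|\omega_0|/b\le h(A)B^{-a}w,\qquad w:=(A/|y_1|)^\gamma(B/y_2)^a.
\]
Since $\gamma(1+a)/a=1/2$, integrating first in $y_2$ shows that
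\[
\int_{\{w>1,\ |y_1|\le A\}}w^8y_2^a\,dy\le CB^{1+a}\int_0^A(A/y_1)^{1/2}dy_1\le Cr^{2+a}.
\]
Hence $\int_Ew^8y_2^ady\le Cr^{2+a}$. As $\int_{H\cap B_r}|\omega|^8\le r^{7a}\int_E|\omega_0/b|^8b$, the left side of \eqref{3.8} is at most $Ch(A)(r/B)^a=Ch(A)(A/r)^\theta$. This is at most $C\Omega(r)$ by \eqref{3.1}, \eqref{3.3}, and (E).

\medskip\noindent{\bf Step 2: The velocity.}
Let $\zeta$ be a smooth radial cutoff, equal to $1$ on $B_{20}$ and supported in $B_{40}$. Then $\Phi:=\zeta\Psi$ is the Green potential of
\[
F=\omega+a\,\partial_2(\Phi/x_2)+F_0,
\]
where $F_0$ is supported in $\{20\le|x|\le40\}$ and $|F_0|\le C$. The number $M:=\sup_rN_r(F)/\Omega(r)$ is finite, because at each fixed time $F=O(|x|)$ and $\Omega(r)/r$ has a positive limit at $0$. From \eqref{2.4}, \eqref{3.5}, and \eqref{3.8} we get $M\le C+CaM$. So for small $a$,
\begin{equation}\label{3.9}
N_r(F)+\|F\|_r\le C\Omega(r)\quad(r>0),\qquad\|F-\omega\|_r\le Ca\,\Omega(r)\quad(r\le10).
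\end{equation}
On $H\cap B_{20}$ we have $u=(-\partial_2\Phi-a\Phi/x_2,\,\partial_1\Phi)$. Thus \eqref{2.4} and Morrey's inequality give
\begin{equation}\label{3.10}
\big|u(x)-\lambda_r(-(1+a)x_1,\,x_2)\big|\le Cr\,\Omega(r)\qquad(r/2\le|x|\le2r,\ r\le4).
\end{equation}

We now use the sign of $\omega$. It is non-negative on $Q$, and by \eqref{3.6} it is at least $c\Omega(|y|)$ where $y_2\le y_1$ and $|y|\le1/10$. So \eqref{3.9} implies $\lambda_r\ge c\int_r^1\Omega(r')\frac{dr'}{r'}-C$ for $r\le1$. The lower bound in \eqref{3.5}, used inside the integral and then with $r'=1$, shows that this integral is at least $ca^{-1/2}(\Omega(r)-2\Omega(1))$. Since $\lambda_r\ge-C$ for $r\ge1$, we obtain
\begin{equation}\label{3.11}
\lambda_r\ge a^{-1/2}(c\,\Omega(r)-C)\qquad(r\le4).
\end{equation}

Next let $x\in\mathcal C_t\cap B_2$, and write $x^\flat:=(x_1,0)$ and $\Omega=\Omega(x_1)$. We claim that
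\begin{gather}
|S(x_1)|+|\partial_2u_1(x^\flat)|\le C_*\Omega,\qquad\frac1a+\frac{u_2(x)}{x_2}-\frac{u_1(x)}{x_1}\ge ca^{-1/2}\Omega,\label{3.12}\\
|\nabla u(x)-\nabla u(x^\flat)|+\frac{|u_1(x)-u_1(x^\flat)|}{x_1}\le\eta:=C_*\Omega\Big(\frac k{K-k}\Big)^{1/2},\label{3.13}\\
\Big|\frac{u_2(x)}{x_2}-\frac{u_2(x')}{x_2'}\Big|+|S(x_1)-S(x_1')|\le C_*\Omega\,\delta^{1/2}\qquad\Big(x'\in\mathcal C_t,\ \delta=\frac{|x-x'|}{x_1}\le\frac12\Big).\label{3.14}
\end{gather}

To see this, note that $L(x_1x_2)=0$, so $L\Phi_r=\omega(r\,\cdot)$ on the annulus in \eqref{2.4} when $r\le4$. Multiply $\Phi_r$ by a cutoff supported in $B_{1/2}(1,0)$ and apply the boundary Schauder estimate for the Laplacian. The term with the factor $a$ is absorbed, and the commutator is of first order, so it is bounded in $C^{1/2}$ by \eqref{2.4}. With \eqref{3.7}, we get
\begin{equation}\label{3.15}
\|\Phi_r\|_{C^{2,1/2}(H\cap B_{1/4}(1,0))}\le C_*\Omega(r).
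\end{equation}
This and \eqref{3.11} prove the claims where $x_2\le x_1/8$.

Where $x_2\ge x_1/8$, take $r=|x|$ and note that $|\lambda_r-\lambda_{x_1}|\le C_*\Omega$. The claims not involving $\nabla u(x)$ follow from \eqref{3.11} and the $C^{1,1/2}$ bound on $\Phi_r$ implied by \eqref{2.4}. The same bound and \eqref{3.7} show that $\Delta\Phi_r$ has $C^{1/2}$ norm at most $C_*\Omega$ on the ball of radius $c_*(K-k)$ around $x/r$. The $L^4$ average of $\nabla^2\Phi_r$ on this ball is at most $C_*\Omega(K-k)^{-1/2}$, so the interior Schauder estimate gives \eqref{3.13}.

\medskip\noindent{\bf Step 3: Positivity on the shore.}
For $r\le1/(20K)$ and $1\le R\le K$, let
\[
I(r,R):=\int_1^R(1-\sigma(rs))\frac{ds}s=\log\frac{R\,h(Z(r))}{h(Z(Rr))}.
\]
We will show that
\begin{equation}\label{3.16}
S(r)\ge\Big(\frac{\max\{I(r,R),0\}}{\pi R^3}-C\eps\Big)\Omega(r).
\end{equation}

Let $g$ be the odd function equal to $e^{a\Lambda(r,0)}h(Z(y))$ for $y\in[0,1]$ and to $g(1)(2-y)_+$ for $y\ge1$. We also regard $g$ as the function $g(x_1)$ on $H$. Then $g(r)=\Omega(r)$, and \eqref{3.4}, \eqref{3.5}, \eqref{3.9} give
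\[
\|F-g\|_{r'}\le C\Omega(r)\max\{(r'/r)^{3/2},r/r'\}\qquad(r'>0).
\]
If $r'\in[r/K,Kr]$, then $C$ here can be replaced by $CK^{-1/8}+C_*a^{1/4}$. Indeed, on the part of the annulus lying in $\mathcal C_t$ or its mirror image, \eqref{3.6} and (B) give $|\omega-g|\le C_*a^{1/4}|g|$. The rest has relative measure at most $C/K$, and there we use H\"older's inequality with \eqref{3.8} and the analogous $L^8$ bound for $g$. The term $F-\omega$ is covered by \eqref{3.9}. It follows that
\[
N_r(F-g)\le(CK^{-1/8}+C_*a^{1/4})\Omega(r).
\]

On $H\cap B_{1/8}(1,0)$, the function $(F-g)(r\,\cdot)$ is bounded by $C_*a^{1/4}\Omega(r)$ and has $C^{1/2}$ norm at most $C_*\Omega(r)$, by \eqref{3.6}, \eqref{3.7}, and \eqref{3.15}. Its $C^{1/4}$ norm is thus at most $C_*a^{1/8}\Omega(r)$. We now fix $K$ large and then take $a$ small, so that \eqref{2.5} yields $|S_F(r)-S_g(r)|\le\eps\Omega(r)$.

On $(0,1)$ we have $g-yg'=(1+2\eps-\sigma)g-2\eps g$, with the first term non-negative, and $g-yg'\ge0$ on $(1,\infty)$. Also, $g(rs)\ge s^{-a}\Omega(r)$ for $s\in[1,R]$. Lemma \ref{L.2.2} therefore gives
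\[
S_g(r)\ge\frac{\Omega(r)}{\pi R^3}\int_1^R(1+2\eps-\sigma(rs))\frac{ds}s-C\eps\,\Omega(r).
\]
Since $S=(1+a)S_F$, we obtain \eqref{3.16}.

\medskip\noindent{\bf Step 4: Improvement of (D).}
Let $z_*:=1/(40K)$. If $z\ge z_*$, then $X(t,z)\ge z_*/2$, so $|\rho|+\tau\le C_*a$ by \eqref{3.5} and \eqref{3.12}. This improves (D) and (E) for such $z$. So let $z\le z_*$, and write $r:=X(t,z)\le1/(20K)$ and $\tau=\tau(t,z)$. We claim that there is an absolute constant $C_1\ge e^4$ such that
\begin{equation}\label{3.17}
I(r,R)\ge1\qquad\text{whenever}\quad R:=\frac{C_1}{\min\{c_0\tau,1\}}\le\frac1\eps.
\end{equation}

Suppose that $I(r,R)<1$. Since $2\eps\log R\le1$, \eqref{3.4} shows that $I(r,s)\le2$ for all $s\in[1,R]$. That is, $z_s:=Z(t,rs)$ satisfies $h(z_s)\ge e^{-2}s\,h(z)$. For $t'\le t$ we have $\rho(t',\cdot)\le\rho(t,\cdot)+1$ by (D), so
\[
\log\frac{X(t',z_s)}{X(t',z)}=\int_z^{z_s}e^{\rho(t',z')}\frac{dz'}{z'}\le e\log s.
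\]
For small $a$ we have $s^{e\theta}\le2$. Then \eqref{3.3}, (D), and (E) give
\[
\Omega(t',X(t',z_s))\ge\tfrac12e^{-4}s\,\Omega(t',X(t',z)),
\]
and hence $\tau(t,z_s)\ge\frac12e^{-4}s\tau$. Take $C_1:=4e^8$. For $s\in[e^{-4}R,R]$ we get $c_0\tau(t,z_s)\ge2$, so $\rho(t,z_s)\ge1$ by (D), and $\sigma(rs)\le e^{-1}$ by \eqref{3.4}. But then $I(r,R)\ge4(1-e^{-1})-2\eps\log R>1$, a contradiction. This proves \eqref{3.17}.

With $c_1:=1/(\pi C_1^3)$, we obtain from \eqref{3.16} and \eqref{3.17} that
\[
\partial_t\rho\ge\big(c_1\min\{c_0\tau,1\}^3-C\eps\big)\partial_t\tau.
\]
(If $R>1/\eps$, the first term in the parentheses is below $\eps$ and we use \eqref{3.16} with $R=1$.) We now choose $c_0:=c_1/16$ and take $\eps$ small. The factor in parentheses is always at least $-C\eps$. It is non-negative once $c_0\tau\ge C\eps^{1/3}$, and it is at least $c_0$ once $c_0\tau\ge1/2$. Therefore
\[
\rho(t,z)\ge-Cc_0^{-1}\eps^{4/3}\ge-\frac\eps2,\qquad\rho(t,z)-\rho(s,z)\ge c_0[\tau(t,z)-\tau(s,z)]-\frac23,
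\]
which improves (D).

\medskip\noindent{\bf Step 5: Improvement of (A), (B), and (C).}
Let $x(s)$, $s\in[0,t]$, be a trajectory with $x(t)\in\Sigma_t$, and write $\Omega=\Omega(s,x_1(s))$. By \eqref{3.12}, $k'\ge ca^{-1/2}\Omega k$ along it while it lies in the sector. Hence $x(s)\in\mathcal C_s\cap B_2$ for all $s\le t$, and
\begin{equation}\label{3.18}
\int_0^t\eta\,ds\le C_*\sqrt a\int_0^K\frac{dk}{\sqrt{k(K-k)}}\le C_*\sqrt a.
\end{equation}

We compare $x$ with the shore trajectory $\bar x(s):=X(s,Z(t,x_1(t)))$. For fixed $s$, the function $s'\mapsto\log X(s,Z(s',x_1(s')))$ goes from $\log x_1(s)$ to $\log\bar x(s)$ as $s'$ goes from $s$ to $t$. Its derivative is $e^{\rho(s,\cdot)-\rho(s',\cdot)}(u_1(x)-u_1(x^\flat))/x_1$, which is bounded by $e\eta$ due to (D) and \eqref{3.13}. So $|\log(x_1/\bar x)|\le C_*\sqrt a$. Now \eqref{3.14}, \eqref{3.5}, and (D) for $\bar x$ yield
\begin{equation}\label{3.19}
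\int_s^tS(s',x_1(s'))\,ds'\ge\Big(\frac{c_0}3-C_*a^{1/4}\Big)\int_s^t\Omega\,ds'-1\ge\frac{c_0}4\int_s^t\Omega\,ds'-1.
\end{equation}

Let $f$ be any function transported by the flow, and let $P_1:=x_1\partial_1f$ and $P_2:=e^{-s/a}x_1\partial_2f$ along $x(s)$. Then
\begin{align*}
P_1'&=-\Big(\partial_1u_1-\frac{u_1}{x_1}\Big)P_1-e^{s/a}\partial_1u_2\,P_2,\\
P_2'&=-e^{-s/a}\partial_2u_1\,P_1-\Big(\frac1a+\partial_2u_2-\frac{u_1}{x_1}\Big)P_2.
\end{align*}
We replace the coefficients by their values at $x^\flat$, where $\partial_1u_2=0$ and $\partial_2u_2=\lim u_2/x_2$. With $P:=\max\{|P_1|,|P_2|\}$, \eqref{3.12} and \eqref{3.13} give
\begin{equation}\label{3.20}
|P_1|'\le-S(x_1)|P_1|+C\eta P,\qquad|P_2|'\le-ca^{-1/2}\Omega|P_2|+C_*\Omega|P_1|+C\eta P.
\end{equation}
For small $a$, it follows that $P'\le(C\eta-S(x_1))P$ almost everywhere. So \eqref{3.18} and \eqref{3.19} imply $P(t)\le3P(s)\exp(-\frac{c_0}4\int_s^t\Omega)$, and thus
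\begin{equation}\label{3.21}
(x_1|\nabla f|)(t)\le9\exp\Big(-\frac{c_0}4\int_s^t\Omega\,ds'\Big)(x_1|\nabla f|)(s).
\end{equation}
Taking $s=0$ and $f=v\cdot Y$ with $|v|=1$, we get $x_1|\nabla Y|\le9Y_1$. For $f=\log Y_1$ we have $P\le3$ and $P_2(0)=0$, so \eqref{3.20} and \eqref{3.18} give $|P_2|\le C_*\sqrt a$. This improves (A).

Let $x,x',\delta$ be as in (B). The segment joining $x$ and $x'$ lies in $\Sigma_t$ and has length at most $2\delta$ in the metric $|dx|/x_1$. By \eqref{3.21}, its preimage at time $s$ has length at most $18\delta$. So $\Omega$ varies along this preimage by a factor of at most $3$. Then \eqref{3.21} bounds the length by $18\delta\exp(-\frac{c_0}{12}\int_s^t\Omega)$, with $\Omega$ taken along the trajectory of $x$. From \eqref{3.14} we now obtain
\[
|\Lambda(t,x)-\Lambda(t,x')|\le C_*\delta^{1/2}\int_0^t\Omega\exp\Big(-\frac{c_0}{24}\int_s^t\Omega\,ds'\Big)ds\le C_*\delta^{1/2},
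\]
which improves (B).

For (C), consider a trajectory with $x(t)\in Q\cap B_{3/4}$. If $x_2(t)\le x_1(t)$, then $Y_1\le2Z(t,|x(t)|)$ by \eqref{3.6}. Otherwise let $s$ be the last time before $t$ at which $x_2=x_1$, or $s:=0$ if there is none. In either case $Y_1\le2Z(s,x_2(s))$. On $(s,t)$, \eqref{3.10} and \eqref{3.11} with $r=x_2$ give
\[
\frac d{ds'}\log Z(s',x_2(s'))=e^{-\rho}\,\frac{u_2(x)-u_1(x_2,0)}{x_2}\ge-Ca^{-1/2}.
\]
Since $t\le a$ and $Y_1$ is constant along the trajectory, we get $Y_1\le3Z(t,|x(t)|)$. This improves (C).

\medskip\noindent{\bf Step 6: The clocks are bounded.}
We finally show that
\begin{equation}\label{3.22}
\tau(t,z)\le a^{-1/2}+1\qquad(t\le T,\ z\le3/2).
\end{equation}
This improves (E), because $\rho\le C_*\tau$ by \eqref{3.12}.

Suppose that $\tau(t_1,z)=a^{-1/2}$ for some $t_1\le T$. Then $z\le z_*$. For $z'\in[z/4,z]$ and $t\le T$, we have from \eqref{3.1}, \eqref{3.3}, (D), and (E) that
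\begin{equation}\label{3.23}
\partial_t\tau(t,z')\ge c\Big(\frac{X(t,z)}{X(t,z')}\Big)^\theta\partial_t\tau(t,z).
\end{equation}
In particular, $\tau(t,z')\ge ca^{-1/2}$ for $t\ge t_1$. For such $t$ and small $a$, (D) yields
\[
\log\frac{X(t,z)}{X(t,z/4)}=\int_{z/4}^ze^{\rho(t,z')}\frac{dz'}{z'}\ge\exp(c_*a^{-1/2}-1)\ge a^{-2}.
\]
So \eqref{3.23} shows that after time $t_1$, the clock of $z/4$ runs at least $ce^{1/(2a)}$ times faster than that of $z$. But (D) and (E) also give $\tau(t,z/4)\le C_*/a$. Hence
\[
\tau(t,z)-\tau(t_1,z)\le C_*a^{-1}e^{-1/(2a)}\le1,
\]
which proves \eqref{3.22}.

All of (A)--(E) have now been improved, under smallness conditions on $a$ that do not involve $\ell$. Therefore they hold for all $t<\min\{T^*,a\}$, and so does \eqref{3.22}. On the other hand, \eqref{3.10} and \eqref{3.11} give $u_1(r,0)\le Ca^{-1/2}r$, so $X(t,\ell)\le2\ell$. Then \eqref{3.3} and (E) imply $\tau(t,\ell)\ge c\ell^{-\gamma}t$. It follows that
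\[
\min\{T^*,a\}\le Ca^{-1/2}\ell^\gamma.
\]
For small enough $\ell$ the right side is less than $a$, and so $T^*<a$. The continuation criterion from Section \ref{S2} completes the proof.

\section{Proof of Theorem \ref{T.1.2}}

If $\omega_0$ vanishes on $\partial D$, then $\omega_0/b$ is bounded because $a<1$, and the claim follows from \eqref{1.2}.

Assume now that it does not, and that $T^*=\infty$. Let $D^+:=D\cap\{x_1>0\}$ and $\Gamma:=\partial D\cap\{x_1>0\}$. By \eqref{2.3}, the weak $L^4$ closure $\mathcal K$ of $\{\omega(t,\cdot)\,|\,t\ge0\}$ is weakly compact. Each $f\in\mathcal K$ is odd, is non-negative on $D^+$, and satisfies $\int_{D^+}f=\int_{D^+}\omega_0>0$. Let $L\Psi_f=f$ with $\Psi_f|_{\partial D}=0$. Then $\psi:=b\Psi_f$ vanishes on $\partial D^+$ and solves $-\dv(b^{-1}\nabla\psi)=f$, so $\psi>0$ in $D^+$ by the strong maximum principle.

We need a Hopf lemma for this degenerate equation. Given $x^0\in\Gamma$, let $U:=D\cap B_\delta(x^0)$ and $w:=d+\delta^2/2-|x-x^0|^2$. For small $\delta$ we have $U\subseteq D^+$ and
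\[
-L(dw)=d\Delta w+(2+a)\nabla d\cdot\nabla w+(1+a)w\Delta d=(2+a)|\nabla d(x^0)|^2+O(\delta)>0
\]
on $U$. On $\partial U$, the function $d^{1+a}w$ is positive only where $d>\delta^2/2$. So there is $\kappa>0$ such that $\psi\ge\kappa d^{1+a}w$ on $\partial U$, and hence on $U$. Thus $\Psi_f/d>0$ at $x^0$.

By \eqref{2.2}, the map $f\mapsto\Psi_f/d$ is continuous from $\mathcal K$ to $C(\bar D)$. So on each compact subarc of $\Gamma$, the function $\Psi/d$ has a positive lower bound independent of $t$. Since $u=(1+a)(\Psi/d)\nabla^\perp d$ on $\partial D$, every trajectory on $\Gamma$ converges to the origin. In particular, if $\Gamma_0\subseteq\Gamma$ is a compact arc on which $\omega_0>0$, then the length of its image under the flow tends to $0$.

Let $j$ be the factor by which the flow has stretched arc length at a point of $\Gamma_0$, and let $\nu$ be the limit at that point of $d(x(t))/d(x(0))$. Preservation of $b\,dx$ shows that $j\nu^{1+a}=|\nabla d(x(t))|/|\nabla d(x(0))|\ge c$. Hence $\omega=\omega_0\nu^a\ge c\,\omega_0j^{-a/(1+a)}$ along the trajectory. As $\min_{\Gamma_0}j\to0$, we conclude that $\|\omega(t,\cdot)\|_{L^\infty}\to\infty$.

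\end{document}
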